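\documentclass[final,3p,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\be}{\mathbf{e}}

\begin{document}
\begin{frontmatter}
\title{Global Well-Posedness of the 3D Navier--Stokes Equations
with a Pointwise Nonlinear Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth coefficient $\sigma$ of polynomial growth such that the
Navier--Stokes equations on the three-dimensional torus, driven by the It\^o
noise $\sigma(x,u(t,x))\,dW$, have a unique global solution with probability
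one. The coefficient depends on no norm of the solution and vanishes below a
prescribed speed. The same coefficient serves every positive viscosity, bounded
force and continuous initial velocity. The main step is a Lyapunov estimate on
small cubes, which shows that the pressure spreads the noise from one point over
the whole torus.
\end{abstract}
\end{frontmatter}

\section{Introduction}

We study the global solvability of the stochastic Navier--Stokes system on
$\T\times(0,\infty)$, $\T=\mathbb R^3/\mathbb Z^3$:
\begin{equation}\label{NS}
\left\{
\begin{array}{l}
du+(u\cdot\nabla u-\nu\Delta u)\,dt+\nabla dp
 =f\,dt+\sum_{k=0}^\infty\sigma_k(x,u(t,x))\,dW^k_t,\\[2pt]
\nabla\cdot u=0,\qquad u(0)=u_0.
\end{array}\right.
\end{equation}
Here $u$ is the velocity of an incompressible fluid, $p$ is the periodic
pressure, $\nu>0$ is the viscosity and $f$ is an external force. The $W^k$ are
independent Brownian motions on a filtered probability space
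$(\Omega,\cF,\{\cF_t\},\PP)$ satisfying the usual conditions. The stochastic
integral is that of It\^o, so the noise contains no hidden drift. The noise is
\emph{pointwise}: its coefficient at $x$ depends on the solution only through
the velocity at $x$.

Whether a random force can prevent singularities in a fluid is a basic question
of stochastic fluid mechanics. One group of results gives global regularity with
high probability, for a noise adjusted to the size of the data. See \cite{GV,RZZ}
for linear multiplicative noise, \cite{FL,Ag} for transport noise, and
\cite{BK,Ch} for recent variants. A second group gives global existence with
probability one for all data. It uses a nonlinear noise of the type
$F(\|u\|)\,u\,dW$, where $\|u\|$ is a norm of the whole solution. See
\cite{RTW,HLL} for general frameworks, \cite{BMX} for the Euler equations,
\cite{CL,BZZ} for the Navier--Stokes equations, and \cite{CZZ} for the
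Keller--Segel system. Such a noise is nonlocal: when the solution grows at one
point, the noise is strengthened everywhere at once.

Chen and Zhang recently showed that a pointwise noise suffices for semilinear heat
equations \cite{CZ1} and for Keller--Segel systems \cite{CZ2}. There the noise
acts on a scalar unknown, which in \cite{CZ2} is compared with a scalar
stochastic differential equation. To our knowledge the corresponding problem for
\eqref{NS} has remained open. The obstacle is the pressure. There is no comparison
principle, and the divergence-free part of a field such as $|u|^ru$ is in general
parallel to $u$ neither as a function nor pointwise. The It\^o correction of
$\log\|u\|$ then need not be negative.

\vskip 0.3cm
In this paper we construct a pointwise noise for which \eqref{NS} is almost
surely globally well posed. We start from the method of Chen, Zhai and Zhang
\cite[Section 5]{CZZ}, which builds on \cite{HLL}. One localizes the equation,
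chooses a Lyapunov function whose It\^o correction has the right sign, and
controls the remaining martingale by the exponential supermartingale inequality.
We apply this method on small cubes, to bound the volume on which the noise is
switched off.

The noise consists of infinitely many levels, each acting in its own range of
speeds. A level has one component with a very short correlation length. When this
component acts in a cube, the pressure transmits a small part of it to the
neighbouring cubes. The Lyapunov estimate shows that this is enough to switch the
noise on there too. The noise therefore covers nearly the whole torus before the
nonlinearity has time to act. From then on the second component of the level is
nearly an affine function of $u$. With a probability bounded below independently of
the level, it traps the solution near a uniform stream. To blow up, a solution
would have to escape infinitely many such traps.

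Three further ideas are borrowed. Self-similar supersolutions for martingales with
controlled variance are used in \cite{AZ}; see also \cite{GPZ}. Propagation from
block to block is a classical way to prove survival, used for an SPDE in
\cite{MT}. Removing a linear noise by an exponential martingale is the device of
\cite{GV,RZZ}.

\vskip 0.3cm
Section 2 defines the noise and states the result. Local solutions are constructed
in Section 3. Section 4 proves that the noise spreads, and Section 5 deduces
global existence.

\section{Statement of the Main Result}

We write $\|\cdot\|_p$ for the norm of $L^p(\T)$, $|A|$ for the volume of a set,
$|x|$ for the distance from $x\in\T$ to $0$, and $\be=(1,0,0)$. Let $\mathbb X$ be
the space of continuous divergence-free fields with the norm $\|\cdot\|_\infty$.
Let $\Pi$ be the orthogonal projection of $L^2$ onto the divergence-free fields,
constants included. Put $S(t)=e^{\nu t\Delta}$, with kernel $p_t$. The kernel of
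$S(t)\Pi$ is the symmetric matrix
\[
\Gamma_t=p_tI+\nu\int_t^\infty\nabla^2p_r\,dr .
\]
The following facts are classical. Parts (i) and (ii) follow from this formula,
the Gaussian bounds for $p_t$, and the identity
$\nu\int_0^\infty p_r\,dr=(4\pi|x|)^{-1}$ for the heat kernel of $\mathbb R^3$.
Part (iii) follows from the boundedness of the Riesz transforms and the
Marcinkiewicz--Zygmund theorem \cite{Gr}.

\begin{lem}\label{kernel}
\begin{itemize}
\item[(i)] For $0<t\le1$ and $j=0,1,2$,
$|\nabla^j\Gamma_t(x)|\le C(|x|+\sqrt t)^{-3-j}$. In particular
$\|\Gamma_t\|_1\le C\log(2/t)$ and $\|\Gamma_t\|_2^2\le Ct^{-3/2}$. For $j=1,2$
and all $t>0$, $\|\nabla^j\Gamma_t\|_1\le Ct^{-j/2}$.
\item[(ii)] Let $D(x)=(3x\otimes x-|x|^2I)/(4\pi|x|^5)$. For $0<t\le1$ and
$0<|x|\le1/4$,
\[
|\Gamma_t(x)-D(x)|\le C(1+t|x|^{-5}),\qquad |D(x)\be|\ge(4\pi|x|^3)^{-1}.
\]
\item[(iii)] For $1<p<\infty$, $S(t)\Pi$ is bounded on $L^p(\T;\ell^2)$,
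uniformly in $t$.
\end{itemize}
\end{lem}

We also use two concentration inequalities. Let $N$ be a continuous local
martingale in a Hilbert space, with $N_0=0$ and scalar quadratic variation
$\langle N\rangle$. For $b>0$, It\^o's formula shows that
$\cosh(b|N|)e^{-b^2\langle N\rangle/2}$ is a supermartingale (cf.\ \cite{Pi}).
Taking $b=y/a^2$ gives
\begin{equation}\label{exp}
\PP\big(|N_t|\ge y,\ \langle N\rangle_t\le a^2\big)\le2e^{-y^2/(2a^2)} .
\end{equation}
Next let $G$ be a centred Gaussian vector in a Hilbert space whose covariance
operator has norm at most $a^2$, and let $J$ be a function with Lipschitz constant
$b$. Then (see \cite{Le})
\begin{equation}\label{gauss}
\PP\big(J(G)\ge\EE J(G)+y\big)\le e^{-y^2/(2a^2b^2)} .
\end{equation}

\vskip 0.3cm
We now define the noise. For $n\ge1$ put
\begin{equation}\label{par}
\begin{gathered}
L_n=8^n,\qquad M_n=2^{L_n^2},\qquad R_n=M_n^5,\qquad \bar v_n=R_n\be,\\
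\lambda_n=M_n^{10},\qquad \eps_n=M_n^{-40},\qquad \Lambda_n=M_n^{42}.
\end{gathered}
\end{equation}
Thus $M_{n+1}=M_n^{64}$. Fix a smooth $\vartheta:[0,\infty)\to[0,1]$ which is $0$
on $[0,1]$ and $1$ on $[2,\infty)$. For $v\in\mathbb R^3$ set
\[
\chi_n(v)=\vartheta\Big(\frac{|v|}{M_n}\Big)
\Big(1-\vartheta\Big(\frac{|v|}{4R_n}\Big)\Big),\qquad
g_n(v)=\chi_n(v)\,\vartheta\Big(\frac{4|v-\bar v_n|}{R_n}\Big).
\]
The $\chi_n$ are supported in the disjoint shells $M_n\le|v|\le8R_n$. Fix a smooth
radial $\psi\ge0$, supported in the unit ball, with $\int\psi^2=1$. Regard
$\psi_\eps(x)=\eps^{-3/2}\psi(x/\eps)$ as a function on $\T$. Let
$(\xi_k)_{k\ge1}$ be an orthonormal basis of $L^2(\T;\mathbb R^3)$ and put
$\phi_{n,k}=\psi_{\eps_n}*\xi_k$. Then $\sum_k|\phi_{n,k}|^2=3$, and
$\sum_k\phi_{n,k}\,dW^k$ is space-time white noise mollified in space at scale
$\eps_n$.

Given $K>0$, choose $n_0\ge1$ with $M_{n_0}\ge K$ and define
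\begin{equation}\label{sigma}
\sigma_0(v)=\sum_{n\ge n_0}\lambda_n\chi_n(v)(v-\bar v_n),\qquad
\sigma_k(x,v)=\sum_{n\ge n_0}\Lambda_ng_n(v)\phi_{n,k}(x),\quad k\ge1 .
\end{equation}
At most one term of each sum is nonzero at a given $v$. Hence
\[
\sigma\in C^\infty(\T\times\mathbb R^3;\ell^2),\qquad
\|\sigma(x,v)\|_{\ell^2}\le C|v|^{42},\qquad
\sigma(x,v)=0\ \text{ for }|v|\le K .
\]
The noise is spatially homogeneous, in the sense that
$\sum_k\sigma_k(x,v)\otimes\sigma_k(y,v')$ depends on $x,y$ only through $x-y$.

On the data we assume the following.
\begin{itemize}
\item[{\bf (H)}.] $\nu>0$, $u_0\in\mathbb X$, and $f:[0,\infty)\to\mathbb X$ is
measurable and locally bounded.
\end{itemize}
A gradient part of the force can be absorbed in the pressure.

\begin{defn}
A mild solution of \eqref{NS} is an adapted process with continuous paths in
$\mathbb X$ such that, almost surely, for all $t\ge0$,
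\begin{equation}\label{mild}
\begin{split}
u(t)={}&S(t)u_0+\int_0^tS(t-r)\big(f-\Pi\nabla\cdot(u\otimes u)\big)(r)\,dr\\
&+\sum_k\int_0^tS(t-r)\Pi\sigma_k(\cdot,u(r))\,dW^k_r .
\end{split}
\end{equation}
\end{defn}

Our main result is the following. Its proof is completed in Section 5.

\begin{thm}\label{main}
Let $K>0$ and let $\sigma$ be given by \eqref{sigma}. For all $\nu,u_0,f$
satisfying {\bf (H)}, the system \eqref{NS} has a unique global mild solution.
There is an absolute constant $\gamma>0$ such that, for every $T>0$,
\begin{equation}\label{tail}
\PP\Big(\sup_{t\le T}\|u(t)\|_\infty\ge m\Big)\le\frac{C}{(\log m)^\gamma},
\qquad m\ge2,
\end{equation}
where $C$ depends only on $K$, $\nu$, $T$, $\|u_0\|_\infty$ and
$\sup_{t\le T}\|f(t)\|_\infty$.
\end{thm}

The solution coincides with the deterministic one for as long as the speed stays
below $K$. The coefficient is designed for the proof, and the exponent $42$ has
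not been optimized. The noise does not conserve total momentum, and the proof uses
this. We do not decide whether a pure power $|u|^ru\,dW$ prevents blow-up.

\section{Existence and Uniqueness of Local Solutions}

We first estimate the stochastic convolution. For a sequence of vector fields
$h=(h_k)$ put $\|h\|_*=\sup_x(\sum_k|h_k(x)|^2)^{1/2}$. For progressively
measurable $h$ let
\begin{equation}\label{Z}
Z(t,x)=\sum_k\int_0^t[S(t-r)\Pi h_k(r)](x)\,dW^k_r .
\end{equation}

\begin{lem}\label{holder}
If the right-hand side below is finite, then $Z$ has a version with
\[
\EE\|Z\|_{C^{1/8}([0,1]\times\T)}^{64}\le C\,\EE\sup_{r\le1}\|h(r)\|_*^{64}.
\]
\end{lem}

\begin{proof}
For a matrix kernel $G$, Minkowski's inequality gives
$\|G*h\|_*\le\|G\|_1\|h\|_*$. By Lemma \ref{kernel}(i) and
$\partial_t\Gamma=\nu\Delta\Gamma$,
\[
\|\Gamma_r(\cdot+y)-\Gamma_r\|_1\le C\min\Big\{\log\frac2r,\frac{|y|}{\sqrt r}\Big\},
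\qquad
\|\Gamma_{r+s}-\Gamma_r\|_1\le C\min\Big\{\log\frac2r,\frac sr\Big\}.
\]
The squares have integrals over $r\in(0,1)$ at most $C|y|$ and $C\sqrt s$,
respectively. Also $\int_0^s\|\Gamma_r\|_1^2dr\le C\sqrt s$. The
Burkholder--Davis--Gundy inequality now gives
\[
\EE|Z(t,x)-Z(t',x')|^{64}\le C(|t-t'|+|x-x'|)^{16}\,\EE\sup_{r\le1}\|h(r)\|_*^{64}.
\]
Kolmogorov's criterion applies, because $(16-4)/64>1/8$.
\end{proof}

Let $\pi_m$ be the nearest point projection of $\mathbb R^3$ onto $\{|v|\le m\}$.
The \emph{$m$-truncated equation} is \eqref{mild} with $u$ replaced by $\pi_mu$ in
$u\otimes u$ and in $\sigma_k(\cdot,u)$.

\begin{thm}\label{local}
Assume {\bf (H)}. For $m>\|u_0\|_\infty$, the $m$-truncated equation has a unique
global solution $u_m$. Put $\zeta_m=\inf\{t:\|u_m(t)\|_\infty\ge m\}$. Then
$u_{m'}=u_m$ on $[0,\zeta_m]$ for $m'\ge m$. Hence the $u_m$ define a solution $u$
of \eqref{mild} on $[0,\zeta)$, where $\zeta=\lim_m\zeta_m$. Every mild solution
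agrees with $u$ on $[0,\zeta)$.
\end{thm}

\begin{proof}
The truncated coefficients are bounded and Lipschitz. For $T_0\le1$, equip the
continuous adapted $\mathbb X$-valued processes with the norm
$(\EE\sup_{t\le T_0}\|u(t)\|_\infty^{64})^{1/64}$. By Lemmas \ref{kernel}(i) and
\ref{holder}, and since $Z(0)=0$, the right-hand side of the truncated equation
maps this space into itself with Lipschitz constant at most
$C_m(T_0^{1/2}+T_0^{1/8})$. It is a contraction for a small $T_0$ independent of
the initial value, and iteration gives $u_m$.

Suppose that two processes solve the $m$-truncated equation up to a stopping time.
Multiply the integrands by the indicator of the time interval up to that stopping
time. The same estimate then shows that the two processes agree on this interval.
Finally, $u_{m'}$ and any mild solution solve the $m$-truncated equation until
their norm reaches $m$.
\end{proof}

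The mild equations are equivalent to the systems of It\^o equations for the
Fourier coefficients. We may therefore restart them at a stopping time, and apply
It\^o's product rule with a real semimartingale.

\section{Spreading of the Noise}\label{spread}

Fix $T\ge1$, $f_*>0$ and a large $n$. We omit the index $n$ from the quantities in
\eqref{par} and from $\phi_{n,k}$. From here until the end of the proof of
Proposition \ref{level}, $u$ denotes a solution of the $4R$-truncated equation
with $\cF_0$-measurable data satisfying
\begin{equation}\label{data}
\|u_0\|_\infty\le M,\qquad \sup_{t\ge0}\|f(t)\|_\infty\le f_* .
\end{equation}
Constants $C,c>0$, and the meaning of ``$n$ large'', depend only on $\nu,T,f_*$.
Note that $\log M=L^2\log2$, so that $L^C\le M^c$ for large $n$.

A statement holds \emph{with overwhelming probability} (w.o.p.) if it fails with
probability at most $C\exp(-cL^{9/4})$. For an implication, failure means that the
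hypothesis holds and the conclusion does not. Any $M^C$ statements with uniform
constants that hold w.o.p.\ hold simultaneously w.o.p.

Define
\begin{gather*}
G_t(x)=g_n(\pi_{4R}u(t,x))\in[0,1],\qquad \cC_t=\{x:|u(t,x)|<2M\},\\
\rho=\inf\Big\{t:\ \|u(t)\|_\infty\ge4R\ \text{ or }\ \min_x|u(t,x)-\bar v|\le R/2\Big\}.
\end{gather*}
We call $\cC_t$ the \emph{calm set}. By the definition of $g_n$,
\begin{equation}\label{on}
G_t=1\ \text{ outside }\cC_t,\qquad t\le\rho .
\end{equation}
For $s\le t$ write
\begin{equation}\label{dec}
u(t)=S(t-s)u(s)+w_s(t)+\tilde w_s(t),\qquad
w_s(t)=\Lambda\sum_{k\ge1}\int_s^tS(t-r)\Pi(G_r\phi_k)\,dW^k_r .
\end{equation}
Thus $\tilde w_s$ collects the nonlinearity, the force, the noise $\sigma_0$ and
the lower levels of the $\sigma_k$, $k\ge1$. The noise coefficients in
$\tilde w_s$ have $\|\cdot\|_*\le CM^{15}$, since $\Lambda_{n-1}\le M$.

Let $\eta=M^{-100}$ and $\mathbb G=\{0,\eta,2\eta,\dots\}\cap[0,T+2]$. Partition
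$\T$ into congruent cubes $Q$ of side $L\eps$. This is possible because $1/(L\eps)$
is an integer. We write $jQ$ for the concentric cube of side $jL\eps$, and call $Q$
\emph{active} at time $t$ if $|\{x\in Q:G_t(x)=1\}|\ge|Q|/2$. The number of pairs
$(s,Q)$ with $s\in\mathbb G$ is at most $M^C$.

\subsection{Short-Time Estimates}

\begin{lem}\label{sup}
Let $Z$ be given by \eqref{Z} with $\|h(r)\|_*\le M^{50}$, and put
\[
V(t,x)=\sum_k\int_0^t|[S(t-r)\Pi h_k(r)](x)|^2dr .
\]
Let $t_*\in(0,1]$ and $a\ge M^{-50}$ be deterministic. Then w.o.p., if $V\le a^2$
on $[0,t_*]\times\T$, then $|Z|\le L^{5/4}a$ there. The same holds when the time
origin is moved to a bounded stopping time.
\end{lem}

\begin{proof}
Take a net in $[0,t_*]\times\T$ of mesh $\exp(-L^{9/4})$ with at most
$C\exp(4L^{9/4})$ points. For fixed $(t,x)$, $Z(t,x)$ is the terminal value of a
martingale with quadratic variation $V(t,x)$. By \eqref{exp}, the probability that
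$V\le a^2$ and $|Z|\ge L^{5/4}a/2$ at some point of the net is at most
$C\exp(4L^{9/4}-L^{5/2}/8)$. By Lemma \ref{holder} and Markov's inequality,
$\|Z\|_{C^{1/8}}\le\exp(L^{9/4}/16)$ w.o.p. In that case $Z$ differs from its value
at the nearest point of the net by at most $\exp(-L^{9/4}/16)\le a$.
\end{proof}

For measurable $g:\T\to[0,1]$ and $0<\tau\le1$, Parseval's identity and Young's
inequality give
\begin{equation}\label{pars}
\sum_{k\ge1}|[S(\tau)\Pi(g\phi_k)](x)|^2
=\big\|\psi_\eps*\big(g\,\Gamma_\tau(x-\cdot)\big)\big\|_2^2
\le C\min\Big\{\log^2\frac2\tau,\ \eps^3\tau^{-3/2}\Big\}.
\end{equation}
Here we used $\|\psi_\eps\|_2=1$ and $\|\psi_\eps\|_1=C\eps^{3/2}$. The integral of
the right-hand side over $(0,1)$ is at most $CL^4\eps^2$.

\begin{lem}\label{short}
W.o.p., for all $s\in\mathbb G$,
\begin{equation}\label{short1}
\|w_s(t)\|_\infty\le M^3,\qquad\|\tilde w_s(t)\|_\infty\le1,
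\qquad0\le t-s\le2M^{-32},
\end{equation}
and for all $t\in\mathbb G$ with $M^{-86}\le t\le\rho$,
\begin{equation}\label{short2}
\|u(t')-u(t)\|_\infty\le5,\qquad t\le t'\le t+\eta .
\end{equation}
\end{lem}

\begin{proof}
For $w_s$ we have $V\le C\Lambda^2L^4\eps^2=CL^4M^4$. For the stochastic part of
$\tilde w_s$ we have $V\le CM^{30}L^4M^{-32}$. The deterministic integrals in
$\tilde w_s$ are bounded by $CR^2M^{-16}+CM^{-32}\le CM^{-6}$. So \eqref{short1}
follows from Lemma \ref{sup}.

If $t-s\le2M^{-86}$, then \eqref{pars} gives $V\le CM^{84}L^4M^{-86}$ for $w_s$,
so w.o.p.\ $\|w_s(t)\|_\infty\le1$. Now take $s=t-M^{-86}\in\mathbb G$ in
\eqref{dec}. Since $\|u(s)\|_\infty\le4R$ and
$\|\partial_\tau S(\tau)v\|_\infty\le C\tau^{-1}\|v\|_\infty$, we obtain
$\|u(t')-u(t)\|_\infty\le4+C\eta M^{86}R\le5$.
\end{proof}

\subsection{The Variance Transmitted by the Pressure}

For measurable $g:\T\to[0,1]$ put
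\[
q_\tau[g](x)=\sum_{k\ge1}|\be\cdot[S(\tau)\Pi(g\phi_k)](x)|^2
=\int_{\T}\Big|\int_{\T}\psi_\eps(z-y)g(y)\Gamma_\tau(x-y)\be\,dy\Big|^2dz .
\]
The lower bound in the next lemma does not depend on the values of $g$ outside $Q$.

\begin{lem}\label{var}
Let $0<\tau\le\eps^2$.
\begin{itemize}
\item[(i)] If $g=1$ on at least half of $Q$, then $q_\tau[g]\ge c_0L^{-3}$ on $5Q$,
for a constant $c_0\in(0,1)$.
\item[(ii)] If $j\in\{3,5\}$ and $g=0$ on $(j+2)Q$, then $q_\tau[g]\le CL^{-3}$ on
$jQ$.
\item[(iii)] For $p\ge1$, $\int_{\T}q_\tau[g]^p\le C_p\int_{\T}g^{2p}$ and
$\int_{5Q}q_\tau[g]^p\le C_p|Q|$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Fix $x\in5Q$ and let $A=\{z\in3Q:|x-z|\ge L\eps/10\}$. For $z\in A$ and
$|y-z|\le\eps$, Lemma \ref{kernel}(ii) gives
\[
|\Gamma_\tau(x-y)-D(x-z)|\le CL^{-1}(L\eps)^{-3},\qquad
|D(x-z)\be|\ge c(L\eps)^{-3}.
\]
Since $g,\psi\ge0$, the inner integral in $q_\tau[g](x)$ has modulus at least
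$c(L\eps)^{-3}(\psi_\eps*g)(z)$. Moreover,
\[
\int_A\psi_\eps*g\,dz\ge\|\psi_\eps\|_1\,
\big|\{y\in Q:g(y)=1,\ |x-y|\ge L\eps/5\}\big|\ge c\eps^{3/2}|Q| .
\]
By the Cauchy--Schwarz inequality,
$q_\tau[g](x)\ge c(L\eps)^{-6}\eps^3|Q|=cL^{-3}$.

(ii) By Young's inequality,
$q_\tau[g](x)\le C\eps^3\int_{|y|\ge L\eps}|y|^{-6}dy\le CL^{-3}$.

(iii) The first bound is Lemma \ref{kernel}(iii) with exponent $2p$, since
$\sum_k|g\phi_k|^2=3g^2$. For the second, split $g$ into its parts inside and
outside $7Q$, and use the first bound and (ii).
\end{proof}

\subsection{The Lyapunov Estimate}

We show that the calm set is very small near an active cube. The Lyapunov function
has to work for a wide range of variances, because $G_t$ depends on the solution
in an uncontrolled way.

\begin{lem}\label{barrier}
Let $0<\kappa\le1$, $\alpha=\sqrt\kappa/16$ and
$F(z)=\int_{\sqrt{\kappa+z^2}}^\infty e^{-r^2/4}dr$. Then $0<F\le2$, $|F'|\le1$,
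and
\[
\tfrac a2F''(z)+\tfrac z2F'(z)+\alpha F(z)\le a^{50},
\qquad z\in\mathbb R,\quad a\ge\kappa .
\]
\end{lem}

\begin{proof}
Put $s=\sqrt{\kappa+z^2}$. Then
\[
F\le2e^{-s^2/4},\qquad F'=-\frac zs\,e^{-s^2/4},\qquad
F''=\Big(\frac{z^2}{2s}-\frac\kappa{s^3}\Big)e^{-s^2/4}\le1 .
\]
One of $z^2$ and $\kappa$ is at least $s^2/2$. Hence, for $\kappa\le a\le1$,
\[
\frac a2F''+\frac z2F'\le-\Big(\frac{z^2}{4s}+\frac{\kappa^2}{2s^3}\Big)e^{-s^2/4}
\le-\frac s8e^{-s^2/4}\le-\alpha F .
\]
For $a>1$, add $\frac{a-1}2F''\le a^{50}$ to this inequality at $a=1$.
\end{proof}

\begin{lem}\label{occ}
W.o.p., for all $s\in\mathbb G$ and all $Q$, if $Q$ is active throughout
$I=[s,s+\eps^2]$, then
\begin{equation}\label{occ1}
\int_I|\cC_t\cap5Q|\,dt\le L^{-20}\eps^2|Q| .
\end{equation}
\end{lem}

\begin{proof}
It suffices to treat one pair $(s,Q)$. Put $\delta=\eps/M=M/\Lambda$ and
\begin{equation}\label{U}
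U(t)=\Lambda^{-1}\be\cdot\big(S(t-s)u(s)+w_s(t)\big),\qquad t\in I .
\end{equation}
By \eqref{short1}, w.o.p.\ $|U(t)|\le3\delta$ on $\cC_t$ for all $t\in I$.

Let $B=L^{1/2}$ and $\kappa=c_0L^{-7/2}$, and take $F,\alpha$ from Lemma
\ref{barrier}. Then
\begin{equation}\label{alpha}
\alpha=cL^{-7/4},\qquad M^{-2\alpha}\le\exp(-cL^{1/4}).
\end{equation}
For $\tau\ge0$ and $X\in\mathbb R$ define
\[
\Phi(\tau,X)=\omega(\tau)\,F\Big(\frac{X}{\sqrt{B(\tau+\delta^2)}}\Big),\qquad
\omega(\tau)=\Big(\frac{\delta^2}{\tau+\delta^2}\Big)^\alpha .
\]
Lemma \ref{barrier} with $a=q/B$ gives
\begin{equation}\label{super}
\frac q2\Phi_{XX}-\Phi_\tau\le\frac{\omega(\tau)}{\tau+\delta^2}
\Big(\frac qB\Big)^{50},\qquad q\ge c_0L^{-3}.
\end{equation}

Set $X(t,\tau,x)=[S(\tau)U(t)](x)$. For $\tau>0$ this is smooth in $(\tau,x)$, and
it is a real semimartingale in $t$ with
\[
dX=\partial_\tau X\,dt+\sum_{k\ge1}\be\cdot[S(\tau)\Pi(G_t\phi_k)](x)\,dW^k_t .
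\]
By It\^o's formula, the drift of $\Phi(\tau,X)$ is
\[
\frac{d}{d\tau}\big[\Phi(\tau,X)\big]+\frac12q_\tau[G_t]\,\Phi_{XX}-\Phi_\tau .
\]
Our Lyapunov functional is
\[
\mathcal V(t)=\int_0^{\eps^2}\!\!\int_{5Q}\Phi(\tau,X(t,\tau,x))\,dx\,d\tau\ge0 .
\]
Integrate It\^o's formula over $x\in5Q$ and $\tau\in[\tau',\eps^2]$, use the
stochastic Fubini theorem, and let $\tau'\downarrow0$. The limit is justified by
Lemma \ref{var}(iii), the continuity of $U$, and the boundedness of $\Phi$,
$\Phi_X$, $\Phi_{XX}$ and $\Phi_\tau$. We obtain
\begin{align}
\int_I\!\int_{5Q}\Phi(0,U)\,dx\,dt
={}&\mathcal V(s)-\mathcal V(s+\eps^2)
+\int_I\!\int_{5Q}\Phi(\eps^2,X(t,\eps^2,x))\,dx\,dt\notag\\
&+\int_I\!\int_0^{\eps^2}\!\!\int_{5Q}
\Big(\frac12q_\tau[G_t]\,\Phi_{XX}-\Phi_\tau\Big)dx\,d\tau\,dt+N,\label{ito}
\end{align}
where $N$ is the terminal value of a continuous martingale.

Since $\omega(\tau)\le M^{-2\alpha}(\eps^2/\tau)^\alpha$ and $\alpha\le1/16$, the
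first line on the right of \eqref{ito} is at most $CM^{-2\alpha}\eps^2|Q|$. Next,
$|\Phi_X|\le\omega(\tau)\tau^{-1/2}$. Minkowski's inequality and Lemma
\ref{var}(iii) therefore give
\[
\langle N\rangle\le\int_I\Big(\int_0^{\eps^2}\!\!\int_{5Q}
|\Phi_X|\,q_\tau[G_t]^{1/2}dx\,d\tau\Big)^2dt
\le C\big(M^{-2\alpha}\eps^2|Q|\big)^2 .
\]
By \eqref{exp}, w.o.p.\ $|N|\le L^{5/4}M^{-2\alpha}\eps^2|Q|$.

So far we have not used that $Q$ is active. If it is active throughout $I$, then
\eqref{super} applies by Lemma \ref{var}(i). Since
$\int_0^\infty\omega(\tau)(\tau+\delta^2)^{-1}d\tau=1/\alpha$, Lemma
\ref{var}(iii) bounds the triple integral in \eqref{ito} by
\[
C\alpha^{-1}B^{-50}\eps^2|Q|\le CL^{-23}\eps^2|Q| .
\]
Finally, $\Phi(0,U)\ge\int_4^\infty e^{-r^2/4}dr$ wherever $|U|\le3\delta$.
Together with \eqref{alpha}, these estimates prove \eqref{occ1}.
\end{proof}

\subsection{Propagation from Cube to Cube}

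Lemma \ref{occ} concerns a time average. To advance in time we need information at
the end of the interval.

\begin{lem}\label{renew}
W.o.p., for all $s\in\mathbb G$ and all $Q$, if $t=s+\eps^2\le\rho$ and
\eqref{occ1} holds, then
\[
|\{x\in3Q:|u(t,x)|\le3M\}|\le|Q|/2 .
\]
\end{lem}

\begin{proof}
Fix $(s,Q)$. With $U$ as in \eqref{U}, write $U(t)=U_0+U_1-U_2$, where $U_0$ is
$\cF_s$-measurable and
\[
U_1=\sum_{k\ge1}\int_I\be\cdot S(t-r)\Pi\phi_k\,dW^k_r,\qquad
U_2=\sum_{k\ge1}\int_I\be\cdot S(t-r)\Pi\big((1-G_r)\phi_k\big)\,dW^k_r .
\]

The field $U_1$ is centred Gaussian and independent of $\cF_s$. Its variance at
each point is
\[
\int_0^{\eps^2}\|S(\tau)\Pi(\psi_\eps\be)\|_2^2\,d\tau
\ge\frac23\int_0^{\eps^2}\|S(\tau)\psi_\eps\|_2^2\,d\tau\ge c\eps^2 .
\]
The first inequality holds by symmetry in the three coordinates, because the
symbol of $\Pi$ has trace at least $2$. The second follows from Jensen's
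inequality in Fourier space, which gives
$\|S(\tau)\psi_\eps\|_2^2\ge\exp(-2\nu\tau\|\nabla\psi_\eps\|_2^2)$. The covariance
operator of $U_1$ on $L^2(3Q)$ has norm at most
$\eps^2\|\psi_\eps\|_1^2\le C\eps^5$.

For a small constant $b>0$ put
\[
\varphi(y)=\min\Big\{1,\Big(2-\frac{|y|}{b\eps}\Big)_+\Big\},\qquad
J=\int_{3Q}\varphi(U_0+U_1)\,dx .
\]
The density of $U_1(x)$ is at most $C/\eps$, so $\EE[J\mid\cF_s]\le Cb|Q|$. Fix $b$
so that this is at most $|Q|/8$. As a function of $U_1\in L^2(3Q)$, $J$ has
Lipschitz constant at most $|3Q|^{1/2}/(b\eps)$. By \eqref{gauss}, applied
conditionally on $\cF_s$,
\[
\PP(J\ge|Q|/4)\le\exp(-c|Q|\eps^{-3})=\exp(-cL^3).
\]
Thus w.o.p.\ $|U_0+U_1|>b\eps$ on $3Q$, outside a set of volume at most $|Q|/4$.

The field $U_2$ is the terminal value of a martingale in $L^2(3Q)$. Split $1-G_r$
into its parts inside and outside $5Q$. Under the hypotheses of the lemma,
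\eqref{on} and Lemma \ref{var}(ii),(iii) bound its quadratic variation:
\[
\int_I\!\int_{3Q}q_{t-r}[1-G_r]\,dx\,dr
\le C\int_I|\cC_r\cap5Q|\,dr+CL^{-3}\eps^2|Q|\le CL^{-3}\eps^2|Q| .
\]
By \eqref{exp}, w.o.p.\ these hypotheses imply
$\|U_2\|_{L^2(3Q)}^2\le L^{-1/2}\eps^2|Q|$. Then $|U_2|\le b\eps/2$ on $3Q$,
outside a set of volume at most $|Q|/4$.

Outside the two exceptional sets, \eqref{short1} gives
$|u(t)|\ge\Lambda b\eps/2-1=bM^2/2-1>3M$.
\end{proof}

Introduce the stopping times
\[
\theta_0=\inf\{t:\|u(t)\|_\infty\ge M^4\},\qquad
\theta_1=(\theta_0\wedge T)+\eps,\qquad\theta_2=\theta_1+\lambda^{-2}.
\]

\begin{prop}\label{front}
W.o.p., if $\theta_0\le T$, then $\sup_{t\le\theta_1}\|u(t)\|_\infty\le2M^4$, hence
$\theta_1<\rho$, and
\begin{equation}\label{calm}
\int_{\theta_1}^{t\wedge\rho}\Big(\int_{\cC_r}|\Gamma_{t-r}(x-y)|\,dy\Big)^jdr
\le CL^{-16}\lambda^{-2}
\end{equation}
for $j=1,2$ and all $t\in[\theta_1,\theta_2]$, $x\in\T$.
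\end{prop}

\begin{proof}
We argue pathwise on the event where Lemmas \ref{short}, \ref{occ} and \ref{renew}
hold and $\theta_0\le T$.

\emph{Step 1: one cube is active.} By \eqref{data} and \eqref{short1} with $s=0$,
we have $\theta_0>2M^{-32}$. Choose $s\in\mathbb G$ with
$M^{-32}\le\theta_0-s\le M^{-32}+\eta$. Then $\|u(s)\|_\infty\le M^4$ and
\[
\|u(t)-S(t-s)u(s)\|_\infty\le2M^3,\qquad\theta_0\le t\le\theta_1 .
\]
This proves the bound $2M^4$. Let $Q_0$ contain a point where
$|u(\theta_0)|=M^4$. By the smoothing estimates for $S$, the oscillation of
$S(t-s)u(s)$ on $[\theta_0,\theta_1]\times Q_0$ is at most
$CM^4(M^{32}\eps+M^{16}L\eps)\le1$. So $|u|\ge M^4-4M^3-1$ there. By \eqref{on},
$Q_0$ is active throughout $[\theta_0,\theta_1]$.

\emph{Step 2: all cubes are active.} Let $\rho'=\rho\wedge(T+1)$. Suppose that $Q$
is active throughout $[s,t]$, where $s\in\mathbb G$ and $t=s+\eps^2\le\rho'$. Note
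that $t\in\mathbb G$ and $t\ge M^{-86}$. By Lemmas \ref{occ} and \ref{renew},
$|u(t)|>3M$ on at least half of each of the $27$ cubes in $3Q$. By \eqref{short2}
and \eqref{on}, these cubes are active throughout $[t,(t+\eta)\wedge\rho']$. Since
$Q$ is one of them, we can repeat the argument with $s+\eta$ in place of $s$. By
induction, all $27$ cubes are active throughout $[s+\eps^2,\rho']$.

Apply this first to $Q_0$, then to its neighbours, and so on. At most $1/(L\eps)$
rounds reach all cubes, and they end by time $\theta_0+\eta+\eps/L<\theta_1$. Thus
every cube is active throughout $[\theta_1,\rho']$.

\emph{Step 3: proof of \eqref{calm}.} Consider the intervals
$I=[i\eps^2,(i+1)\eps^2]$ contained in $[\theta_1,(t-L^2\eps^2)\wedge\rho]$. By
Step 2 and Lemma \ref{occ}, the calm set fills at most a fraction $L^{-20}$ of each
block $I\times Q$. On such a block, the majorant $(|x-y|+\sqrt{t-r})^{-3}$ from
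Lemma \ref{kernel}(i) varies by at most a constant factor. For $j=1$, these
intervals therefore contribute at most
\[
CL^{-20}\int_0^{\lambda^{-2}}\log\frac2\tau\,d\tau\le CL^{-18}\lambda^{-2}.
\]
On them $\|\Gamma_{t-r}\|_1\le CL^2$, so for $j=2$ they contribute at most
$CL^{-16}\lambda^{-2}$. The remaining times have measure at most $3L^2\eps^2$. They
contribute at most $C\int_0^{3L^2\eps^2}\log^2(2/\tau)\,d\tau\le CL^6\eps^2$, which
is smaller than $L^{-16}\lambda^{-2}$.
\end{proof}

\section{Global Existence}

We keep the setting of Section \ref{spread}. For $|v|\le4R$ we can write
\begin{equation}\label{affine}
\sigma_0(v)=\lambda(v-\bar v)-\lambda H(v),\qquad
|H(v)|\le3R\,\mathbf 1_{\{|v|<2M\}} .
\end{equation}
The projection $\Pi$ leaves the affine part $u-\bar v$ unchanged, and Proposition
\ref{front} makes the rest negligible. We first use this to bring the solution close
to $\bar v$.

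\begin{lem}\label{approach}
Let $\mathcal B\in\cF_{\theta_2}$ be the event that $\theta_0\le T$,
$\sup_{t\le\theta_2}\|u(t)\|_\infty\le2R$ and
$\|u(\theta_2)-\bar v\|_\infty\le R/16$. There is an absolute constant $p_1>0$ such
that
\[
\PP(\mathcal B)\ge p_1\PP(\theta_0\le T)-C\exp(-cL^{9/4}).
\]
\end{lem}

\begin{proof}
For $t\ge\theta_1$ put
\[
\cE_t=\exp\Big(\lambda(W^0_t-W^0_{\theta_1})-\frac{\lambda^2}2(t-\theta_1)\Big),
\qquad z(t)=\bar v+\cE_t^{-1}(u(t)-\bar v).
\]
Let $\mathcal A$ be the event that
\begin{equation}\label{tube}
|\log\cE_t+3\lambda^2(t-\theta_1)|<1/10
\end{equation}
for all $t\in[\theta_1,\theta_2]$. It is independent of $\cF_{\theta_1}$. By Brownian
scaling, its probability is an absolute constant $p_1>0$. Let $\varsigma$ be the
minimum of $\theta_2$ and the first time $t\ge\theta_1$ at which \eqref{tube} fails
or $\|z(t)\|_\infty\ge R/10$. For $\theta_1\le t\le t'<\varsigma$,
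\begin{equation}\label{geom}
e^{-3.1}\le\cE_t\le e^{0.1},\qquad\cE_{t'}\le e^{0.2}\cE_t,\qquad
0.9\,\cE_tR\le|u(t,x)-\bar v|\le1.1\,\cE_tR .
\end{equation}
Also $\|u(t)\|_\infty\le2R$, because $u=(1-\cE)\bar v+\cE z$.

Suppose that $\theta_0\le T$ and that the conclusions of Proposition \ref{front}
hold. If $\rho<\varsigma$, then $|u(\rho)-\bar v|\le R/2$ somewhere, so
$\cE_\rho\le5/9$ by \eqref{geom}. For $\rho\le t<\varsigma$ it follows that
$\|u(t)-\bar v\|_\infty\le1.1\,e^{0.2}\cdot\frac59R<\frac34R$, so $\cC_t$ is empty.
In all cases, therefore, \eqref{calm} remains true with $\varsigma$ in place of
$\rho$.

We have $d\cE^{-1}=\cE^{-1}(-\lambda\,dW^0+\lambda^2dt)$. By \eqref{affine} and
It\^o's product rule, for $\theta_1\le t\le\varsigma$,
\begin{align*}
z(t)={}&S(t-\theta_1)u(\theta_1)
+\int_{\theta_1}^t\cE_r^{-1}S(t-r)\big(f-\Pi\nabla\cdot(u\otimes u)\big)\,dr\\
&+\sum_{k\ge1}\int_{\theta_1}^t\cE_r^{-1}S(t-r)\Pi\sigma_k(\cdot,u)\,dW^k_r
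+\lambda^2\int_{\theta_1}^t\cE_r^{-1}S(t-r)\Pi H(u)\,dr\\
&-\lambda\int_{\theta_1}^t\cE_r^{-1}S(t-r)\Pi H(u)\,dW^0_r
=:I_1+I_2+I_3+I_4+I_5 .
\end{align*}
Insert the factor $\mathbf 1_{\{r<\varsigma\}}$ in the stochastic integrals, so that
Lemma \ref{sup} applies on $[\theta_1,\theta_2]$.

Clearly $\|I_1\|_\infty\le2M^4$ and $\|I_2\|_\infty\le C+CR^2/\lambda\le C$. For
$I_3$, \eqref{pars} and $\Lambda_{n-1}\le M$ give $V\le CL^4M^4$, so w.o.p.\
$\|I_3\|_\infty\le M^3$. By \eqref{calm} with $j=1$,
$\|I_4\|_\infty\le CL^{-16}R$. For $I_5$, \eqref{calm} with $j=2$ gives
$V\le CL^{-16}R^2$, so w.o.p.\ $\|I_5\|_\infty\le CL^{-6}R$.

Thus w.o.p., $\theta_0\le T$ implies $\|z\|_\infty\le R/20$ on
$[\theta_1,\varsigma]$. If $\mathcal A$ also occurs, then $\varsigma=\theta_2$ and
\[
\|u(\theta_2)-\bar v\|_\infty\le1.1\,e^{-2.9}R<R/16 .
\]
Since $\PP(\mathcal A\cap\{\theta_0\le T\})=p_1\PP(\theta_0\le T)$, the lemma
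follows.
\end{proof}

Near $\bar v$ the noise is exactly affine, and it can hold the solution there.

\begin{lem}\label{trap}
On $\mathcal B$,
\[
\PP\Big(\sup_{0\le t\le T}\|u(\theta_2+t)-\bar v\|_\infty\le R/4\ \Big|\
\cF_{\theta_2}\Big)\ge\frac13 .
\]
\end{lem}

\begin{proof}
Move the time origin to $\theta_2$, and now let
\[
\cE_t=e^{\lambda W^0_t-\lambda^2t/2},\qquad
Y_t=\cE_t\Big(\frac R{16}+f_*\int_0^t\cE_r^{-1}dr\Big).
\]
The process $Y$ is independent of $\cF_{\theta_2}$ and solves
$dY=f_*dt+\lambda Y\,dW^0$. Let $\varsigma$ be the minimum of $T$ and the first time
$Y$ reaches $R/8$. By It\^o's formula,
\[
\EE Y_\varsigma\le\frac R{16}+f_*T,\qquad
\lambda^2\,\EE\int_0^\varsigma Y_r^2\,dr\le\EE Y_\varsigma^2\le R^2 .
\]
The first bound gives $\PP(Y_\varsigma=R/8)\le3/5$ for large $n$. Since
$\lambda=R^2$, the second gives $\EE\int_0^\varsigma Y_r^3dr\le1/R$. Hence, with
probability at least $2/5-R^{-1/2}\ge1/3$,
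\begin{equation}\label{Y}
\sup_{t\le T}Y_t<R/8,\qquad\int_0^TY_r^3\,dr\le R^{-1/2}.
\end{equation}

Suppose that $\mathcal B$ and \eqref{Y} occur, and put $y=u-\bar v$. Initially
$\|y\|_\infty\le Y$. As long as $\|y\|_\infty\le2Y$, we have $\|y\|_\infty<R/4$.
Then $\sigma_0(u)=\lambda y$, $\sigma_k(\cdot,u)=0$ for $k\ge1$, and the truncation
has no effect. The product rule gives
\[
(\partial_t+\bar v\cdot\nabla-\nu\Delta)(\cE^{-1}y)
=\cE^{-1}\big(f-\Pi\nabla\cdot(y\otimes y)\big).
\]
The semigroup generated by $\nu\Delta-\bar v\cdot\nabla$ is $S(t)$ followed by a
translation, so it obeys the same $L^\infty$ bounds as $S(t)$. Using that $Y/\cE$ is
nondecreasing, and then H\"older's inequality, we get
\begin{align*}
\|y(t)\|_\infty&\le Y_t+C\cE_t\int_0^t(t-r)^{-1/2}\cE_r^{-1}Y_r^2\,dr\\
&\le Y_t\Big(1+C\int_0^t(t-r)^{-1/2}Y_r\,dr\Big)
\le Y_t\big(1+CR^{-1/6}\big)<2Y_t .
\end{align*}
By continuity, $\|y\|_\infty<2Y<R/4$ on all of $[0,T]$.
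\end{proof}

\begin{prop}\label{level}
For all large $n$, every solution of the $4R$-truncated equation with data as in
\eqref{data} satisfies
\[
\PP\Big(\sup_{t\le T}\|u(t)\|_\infty<4R\Big)\ge\frac{p_1}4 .
\]
\end{prop}

\begin{proof}
By Lemmas \ref{approach} and \ref{trap}, this probability is at least
\[
\PP(\theta_0>T)+\tfrac13\PP(\mathcal B)\ge\tfrac13p_1-C\exp(-cL^{9/4}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$, $\zeta_m$ and $\zeta$ be as in Theorem \ref{local}, and fix $T\ge1$.
Replacing $f$ by $0$ after time $T$ does not change the solution up to $T$. We may
therefore assume that $\|f(t)\|_\infty\le f_*$ for all $t$. Choose $n_1\ge n_0$ such
that $M_{n_1}>\|u_0\|_\infty$ and Proposition \ref{level} holds for all $n\ge n_1$.

Let $n\ge n_1$ and $A_n=\{\zeta_{M_n}\le T\}$, and suppose that $\PP(A_n)>0$. Move
the time origin to $\zeta_{M_n}$ and work under $\PP(\,\cdot\mid A_n)$. The shifted
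$W^k$ are independent Brownian motions for the shifted filtration. The shift of
$u_{4R_n}$ solves the $4R_n$-truncated equation, and its data satisfy \eqref{data}.
Since $4R_n<M_{n+1}$, on $A_{n+1}$ its norm reaches $4R_n$ within time $T$.
Proposition \ref{level} therefore yields
\[
\PP(A_{n+1})\le(1-p_1/4)\,\PP(A_n).
\]
This also holds if $\PP(A_n)=0$. Consequently
\[
\PP(\zeta\le T)\le\PP(A_n)\le(1-p_1/4)^{n-n_1}\longrightarrow0 .
\]
As $T$ is arbitrary, $\zeta=\infty$ almost surely, and $u$ is a global mild
solution. Uniqueness is part of Theorem \ref{local}. Finally,
$\log M_n=64^n\log2$, so the bound on $\PP(A_n)$ gives \eqref{tail} with
$\gamma=-\log(1-p_1/4)/\log64$.
\end{proof}

\end{document}
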